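\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\def\Qbar{\overline{\mathbb Q}}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\K{\mathbb K}
\def\EE{\mathbf E}
\def\GG{\mathbf G}
\def\FF{\mathbf F}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\DeclareMathOperator{\hgt}{ht}

\title{Elliptic periods and values of $E$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The algebraic relations between values of $E$-functions at algebraic points are now completely
understood, but the theory does not compare these values with periods. We prove an algebraic
independence theorem that involves both kinds of numbers. Let $\omega$ be a non-zero period of an
elliptic curve defined over $\Qbar$, and $\eta$ the associated quasi-period. Then, for all algebraic
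$\alpha,\beta,\gamma$ with $\gamma\neq0$, at least two of the numbers $e^\gamma$,
$e^\alpha\omega/\pi$, $e^\beta\eta/\pi$ are algebraically independent. We deduce that some value of
a $G$-function is not a value of any $E$-function, even if numbers algebraic over $\Q(e)$ are allowed
as coefficients. The proof uses an auxiliary function that is a $G$-function in one variable and an
$E$-function in the other, and extrapolates it along an isogeny class.
\end{abstract}

\maketitle

\section{Introduction}

We view $\Qbar$ as a subfield of $\C$. Let $(a_n)$ be a sequence of algebraic numbers such that
$\sum a_nz^n$ satisfies a linear differential equation over $\Qbar(z)$. Suppose that the conjugates
of $a_n$, and the least common denominator of $a_0,\dots,a_n$, grow at most geometrically. Following
Siegel \cite{Si}, one then calls $\sum a_nz^n$ a $G$-function and $\sum a_nz^n/n!$ an $E$-function.
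The values of these functions at algebraic points, after analytic continuation if necessary, form two
rings $\GG$ and $\EE$ \cite{FR14,FR16}. The first contains $\pi$, the logarithms of algebraic numbers
and the periods of elliptic curves over $\Qbar$. The second contains $e$ and $J_0(1)$.

The Siegel--Shidlovskii theorem \cite{Sh}, as refined by Andr\'e \cite{An00,An14} and Beukers
\cite{Be}, shows that every algebraic relation between elements of $\EE$ comes from a relation between
functions; see \cite{AF} for a recent account. On this basis, Adamczewski and Rivoal \cite{AR} gave an
algorithm that lists the algebraic values of an $E$-function at algebraic points. Fischler and Rivoal
\cite{FR19} extended it to algebraic independence.

The next question is when a value of an $E$-function can be a period. It is conjectured that
$\EE\cap\GG=\Qbar$ (see \cite{FR16}), so that the exceptional values found in \cite{AR} should be the
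only ones. As pointed out in \cite{FR26}, it is hard to prove that a naturally occurring number lies
outside $\EE$. The examples given there, such as $1/(e+1)$, are themselves built from elements of
$\EE$. The published results known to us do not even exclude that $\GG\subset\EE$.

On the side of periods, the basic result is the following \cite{Ch}. Let $\Lambda\subset\C$ be a
lattice whose invariants $g_2,g_3$ are algebraic. Let $\omega\in\Lambda\setminus\{0\}$, and let
$\eta=\zeta(z+\omega)-\zeta(z)$ be the associated quasi-period of the Weierstrass zeta function.

\begin{thm}[Chudnovsky, 1976]\label{thm:ch}
The numbers $\omega/\pi$ and $\eta/\pi$ are algebraically independent.
\end{thm}

Nesterenko \cite{Ne} added the nome $e^{2\pi i\tau}$ of the lattice to this pair. Our main result
brings in exponentials of algebraic numbers.

\begin{thm}\label{thm:main}
Let $(\lambda_1,\lambda_2)^T=S\,(\omega/\pi,\eta/\pi)^T$ with $S\in\GL_2(\Qbar)$, and let
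$\alpha,\beta,\gamma\in\Qbar$ with $\gamma\ne0$. Then at least two of the three numbers
$$
e^\gamma,\qquad e^\alpha\lambda_1,\qquad e^\beta\lambda_2
$$
are algebraically independent.
\end{thm}

For instance, for all algebraic $a$ and $b$, two of the numbers $e$, $e^a\pi$, $e^b\,\Gamma(1/4)$ are
algebraically independent. Only the exponential function appears in Theorem~\ref{thm:main}, but
differential Galois theory turns it into a statement about all $E$-functions. Put
$\varpi=\Gamma(1/4)^2/\sqrt{8\pi}$. The numbers $\pi$, $\varpi/\pi$ and $1/\varpi$ belong to $\GG$,
because $\pi=B(\frac12,\frac12)$ and $2\varpi=B(\frac14,\frac12)$ are units of $\GG$ \cite{FR14}.

\begin{thm}\label{thm:EG}
Let $\gamma\in\Qbar^*$, let $\FF$ be the algebraic closure of $\Q(e^\gamma)$ in $\C$, and let
$\EE\FF$ be the ring generated by $\EE$ and $\FF$. Then at least one of the numbers
$$
\pi,\qquad \varpi/\pi,\qquad 1/\varpi
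$$
does not belong to $\EE\FF$. In particular, $\GG\not\subset\EE$.
\end{thm}

These theorems fall short of the conjecture $\EE\cap\GG=\Qbar$. In particular, they do not give the
irrationality of $e+\pi$.

Several ingredients of the proof have a history. The passage from $\tau$ to the points $N\tau$ is that
of the proof of the Mahler--Manin conjecture \cite{BDGP}, and $G$-functions near a degenerate fibre
are used as in Andr\'e's book \cite{An89}. The divided powers are Siegel's. Vanishing along a whole
family of solutions is imposed in the spirit of Chudnovsky's graded Pad\'e approximants \cite{Ch84}.
The Wronskian argument is that of Shidlovskii \cite{Sh} and Bertrand--Beukers \cite{BB}.

The argument rests on the following observation. The algebraic number $1/j(N\tau)$ has degree about
$N$ and is exponentially close to $0$. An auxiliary function that is small there remains small after
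very many differentiations in a second variable. When this variable enters through exponentials, these
derivatives have almost no arithmetic cost, and we obtain about $N$ times more vanishing conditions
than with one variable.

The proof has four steps. In Step~1, we use isogenies to produce many algebraic points at which
solutions of one hypergeometric system recover $\lambda_1$ and $\lambda_2$. In Step~2, we assume that
Theorem~\ref{thm:main} is false, construct an auxiliary polynomial, and show that it vanishes to high
order at all these points. In Step~3, a zero estimate gives a contradiction. In Step~4, we find the
units of $\EE\FF$ and deduce Theorem~\ref{thm:EG}. We end with some remarks on the limits of the
method and three examples.

\section{Step 1: Finding algebraic points near the cusp}

If $\alpha$ and $\beta$ both lie in $\Q\gamma$, then $e^\alpha$ and $e^\beta$ are algebraic over
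$\Q(e^\gamma)$, and Theorem~\ref{thm:main} follows from Theorem~\ref{thm:ch}. Exchanging the two
indices if necessary, we thus assume that
\begin{equation}\label{eq:irr}
\alpha\notin\Q\gamma .
\end{equation}
Since $\eta$ is additive in $\omega$, we may rescale $S$ and assume that
$\Lambda=\Z\omega+\Z\tau\omega$ with $\operatorname{Im}\tau>0$. Let $\K$ be a number field containing
$g_2,g_3,\alpha,\beta,\gamma$ and the entries of $S$. We write $\hgt$ for the absolute logarithmic
Weil height. The length of a polynomial is the sum of the moduli of its coefficients.

We shall use a large integer $h$. The letters $c,c_1,c_2$ denote positive constants that depend on the
data of Theorem~\ref{thm:main} but \emph{not on $h$}. The value of $c$ may change from one occurrence
to the next.

\subsection{The differential system}

Let $E_2,E_4,E_6$ be the normalized Eisenstein series. Near the cusp we take $x=1/j$ as coordinate, so
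that $E_6^2/E_4^3=1-1728x$. Put
$$
F=E_4^{1/4},\qquad G=F\,E_2E_4/E_6,\qquad v=(F,G)^T .
$$
The series $F$, $1/F$ and $G$ lie in $\Z[[x]]$, and are holomorphic near a closed disk $|x|\le r_0$
with $0<r_0<1/1728$. Ramanujan's identities give
$$
v'=Av,\qquad
A=\frac1{12\,\delta}\begin{pmatrix}-(1-1728x)&1-1728x\\-1&1+8640x\end{pmatrix},
\qquad \delta=x(1-1728x).
$$
This is the hypergeometric equation of $F={}_2F_1[\frac1{12},\frac5{12};1;1728x]$. We work with the
adjoint system, for $2\times2$ matrices:
\begin{equation}\label{eq:adj}
X'=-XA .
\end{equation}
For each solution $X$, the vector $Xv$ and the function $(\det X)^2/(1-1728x)$ are constant. The
monodromy group of \eqref{eq:adj} is irreducible and contains a non-trivial unipotent element. Its
Zariski closure therefore contains $\SL_2(\C)$.

\begin{lem}\label{lem:taylor}
Let $d,L\geq1$. There is a positive integer $b\le c^{L(1+\log d)}$ with the following property. Let
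$\delta(x_0)\neq0$, and let $U$ be the solution of \eqref{eq:adj} with $U(x_0)=I$. For $m<L$, the
coefficient of $(x-x_0)^m$ in a product of at most $d$ entries of $U$ equals
$Q(x_0)/(b\,\delta(x_0)^m)$, where $Q\in\Z[x]$ has degree at most $m$ and length at most
$(L+1)^dc^{L(1+\log d)}$.
\end{lem}

\begin{proof}
We have $U=\sum_m Q_m(x_0)\delta(x_0)^{-m}(x-x_0)^m$, where $Q_0=I$ and
$$
(m+1)Q_{m+1}=\delta Q_m'-m\delta'Q_m-\delta AQ_m .
$$
Hence the entries of $Q_m$ lie in $\Q[x]$, and have degree at most $m$ and length at most $c^m$.

The row $(1-1728x)^{1/2}(-G,F)$ satisfies \eqref{eq:adj}, and its entries are $G$-functions that are
linearly independent over $\Q(x)$. By the theorem of the Chudnovskys \cite[Theorem VIII.1.5]{DGS}, the
system satisfies Galochkin's condition: the least common denominator $q_m$ of $Q_0,\dots,Q_m$ is at
most $c^m$. If $m_1\geq\dots\geq m_d$ have sum less than $L$, then $m_i\le L/i$. So we can take
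$b=\prod_{i\le d}q_{\lfloor L/i\rfloor}$.
\end{proof}

\subsection{Isogenous curves}

For a prime $N\in[h,2h]$, put $x_N=1/j(N\tau)$. When $h$ is large, these points are distinct and
\begin{equation}\label{eq:close}
e^{-c_2h}\le|x_N|\le e^{-c_1h},
\end{equation}
where we may assume that $c_1\le1$. Put $\kappa=(\det S)/3\in\K^*$.

\begin{lem}\label{lem:points}
There are a field $\K_N\ni x_N$, of degree at most $4(N+1)$ over $\K$, and a solution $X_N$ of
\eqref{eq:adj} near $x_N$, such that $X_N(x_N)\in\GL_2(\K_N)$ and
\begin{equation}\label{eq:XN}
X_Nv=(\lambda_1,\lambda_2)^T,\qquad (\det X_N)^2=\kappa^2N^2(1-1728x).
\end{equation}
\end{lem}

\begin{proof}
Put $w_1=\omega/\pi$, $w_2=\eta/\pi$, $\Lambda'=\Z\,\omega/N+\Z\tau\omega$ and
$s=\sum_{k=1}^{N-1}\wp(k\omega/N)$. We have the classical formulas $E_2(\tau)=3w_1w_2$ and
$$
E_4(N\tau)=\frac{3g_2(\Lambda')}{4N^4}w_1^4,\qquad
E_6(N\tau)=\frac{27g_3(\Lambda')}{8N^6}w_1^6,\qquad
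NE_2(N\tau)-E_2(\tau)=\frac{3s}{N}w_1^2 .
$$
By V\'elu's formulas \cite{Ve}, the numbers $g_2(\Lambda')$, $g_3(\Lambda')$ and $s$ lie in the field
of definition $\K'$ over $\K$ of the subgroup $\Lambda'/\Lambda$. There are $N+1$ subgroups of order
$N$, so $[\K':\K]\le N+1$.

Thus $F(x_N)=\varphi w_1$ and $(E_4/E_6)(N\tau)=\psi/w_1^2$, where $\varphi^4$ and $\psi$ are non-zero
elements of $\K'$. It follows that
$$
v(x_N)=S_N\begin{pmatrix}w_1\\w_2\end{pmatrix},\qquad
S_N=\begin{pmatrix}\varphi&0\\3\varphi\psi s/N^2&3\varphi\psi/N\end{pmatrix}.
$$
Take $\K_N=\K'(\varphi)$ and $X_N(x_N)=SS_N^{-1}$. Since
$(\varphi^2\psi)^2=(E_4^3/E_6^2)(N\tau)=(1-1728x_N)^{-1}$, both identities \eqref{eq:XN} hold at
$x_N$. Hence they hold identically.
\end{proof}

Let $O_N$ be the set of conjugates of $x_N$ over $\K$.

\begin{lem}\label{lem:count}
Let $h$ be large. Then $\hgt(x_N)\le c\log h$ and $|O_N|\geq h/(c\log h)$. Moreover, there is a set
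$\mathcal N$ of at least $h/(c\log^2h)$ primes in $[h,2h]$ for which the sets $O_N$ are pairwise
disjoint.
\end{lem}

\begin{proof}
The heights of the $j$-invariants of two curves linked by an isogeny of degree $N$ differ by at most
$10+12\log N$ \cite[Theorem 1.1]{Pa}. This gives the first bound, and then
$$
\sum_{x\in O_N}\log^+|1/x|\le c\,|O_N|\log h .
$$
By \eqref{eq:close}, each point $x_{N'}$ in $O_N$ contributes at least $c_1h$ to this sum. Taking
$N'=N$ gives the second bound. Since $|O_N|\le ch$, we also see that $O_N$ contains at most $c\log h$
of the points $x_{N'}$. There are at least $h/(2\log h)$ primes in $[h,2h]$, and the last assertion
follows.
\end{proof}

\section{Step 2: Constructing an auxiliary polynomial and extrapolating}

In Steps 2 and 3, we assume that
\begin{equation}\label{eq:hyp}
\operatorname{trdeg}_\Q\Q(\theta_0,\theta_1,\theta_2)\le1,\qquad\text{where }
\theta_0=e^\gamma,\quad\theta_1=e^\alpha\lambda_1,\quad\theta_2=e^\beta\lambda_2 .
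\end{equation}
We first fix $h$ large enough, and then let an integer $n$ tend to infinity. The symbol $o(n)$ refers
to this limit and may depend on $h$. We put
\begin{gather*}
R=\lceil\log^2h\rceil,\qquad d=\lceil\sqrt h\,R^2\rceil,\\
L=\Big\lfloor\frac nR\Big\rfloor,\qquad J=\Big\lfloor\frac n{R\log n}\Big\rfloor,\qquad
M=\Big\lfloor\frac{hn}{\log n}\Big\rfloor,\qquad T=\Big\lfloor\frac{c_1M}4\Big\rfloor .
\end{gather*}
Note that $J$, $M$ and $T$ are $o(n)$, that $\log J!\le n/R$, and that $M\log M\sim hn$.

We look for a polynomial
$$
P(x,z,Y,X)=\sum p_{i,j,y,\mu}\;x^i\,\frac{J!}{j!}(z-1)^j\,Y^yX^\mu,\qquad p_{i,j,y,\mu}\in\Z .
$$
Here $0\le i<L$, $0\le j<J$, $0\le y\le d$, and $X^\mu$ runs over the monomials of total degree at
most $d$ in the four entries of a matrix $X$. Put
$$
D(z)=\begin{pmatrix}e^{\alpha z}&0\\0&e^{\beta z}\end{pmatrix},\qquad
W(x,u)=\begin{pmatrix}(\lambda_1-u_1G)/F&u_1\\(\lambda_2-u_2G)/F&u_2\end{pmatrix}.
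$$
As $u=(u_1,u_2)$ varies, $W(x,u)$ runs over all matrices $X$ such that
$Xv(x)=(\lambda_1,\lambda_2)^T$. Our auxiliary function is
$$
\Phi(x,z,u)=P\big(x,z,e^{\gamma z},D(z)W(x,u)\big).
$$

\begin{lem}\label{lem:siegel}
There is a non-zero $P$ with $\log\max|p_{i,j,y,\mu}|\le cn/R$ such that, for all $m<n$ and $k<M$, the
coefficient of $x^m(z-1)^k$ in $\Phi$ vanishes identically in $u$.
\end{lem}

\begin{proof}
Let $k_1,k_2$ be the degrees of $X^\mu$ in the two rows of $X$, and put
$\nu=k_1\alpha+k_2\beta+y\gamma$. The monomial $Y^yX^\mu$ contributes $e^{\nu z}W^\mu$ to $\Phi$.

The coefficient of $u_1^{a_1}u_2^{a_2}x^m$ in $W^\mu$ is zero unless $a_1\le k_1$ and $a_2\le k_2$. In
that case it is $\lambda_1^{k_1-a_1}\lambda_2^{k_2-a_2}$ times an integer of modulus at most
$c^dr_0^{-m}$. We also have
$$
\Big(\frac d{dz}\Big)^k\Big(\frac{(z-1)^j}{j!}e^{\nu z}\Big)\Big|_{z=1}=\binom kj\nu^{k-j}e^\nu
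$$
and
$$
e^\nu\lambda_1^{k_1-a_1}\lambda_2^{k_2-a_2}
=e^{a_1\alpha+a_2\beta}\,\theta_0^y\,\theta_1^{k_1-a_1}\theta_2^{k_2-a_2}.
$$
Multiply the condition indexed by $(a_1,a_2,m,k)$ by $e^{-a_1\alpha-a_2\beta}k!/J!$. It becomes a
linear equation whose coefficients lie in the $\K$-span of the monomials of degree at most $d$ in each
of $\theta_0,\theta_1,\theta_2$. By \eqref{eq:hyp}, this span has dimension at most $cd$ over $\Q$.

Expand in a $\Q$-basis of the span, chosen independently of $n$, and clear denominators. We obtain
$\mathcal E\le cd^3nM$ equations with integer coefficients. Since $M=o(n)$, these coefficients are
bounded by $r_0^{-n}e^{o(n)}\le e^{cn}$. The number of unknowns is $\mathcal U\geq d^5LJ/24$, so that
$$
\mathcal E/\mathcal U\le chR^2/d^2\le c/R^2 .
$$
Siegel's lemma gives a non-zero integer solution bounded by
$(\mathcal Ue^{cn})^{\mathcal E/(\mathcal U-\mathcal E)}\le e^{cn/R}$.
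\end{proof}

We fix such a polynomial $P$.

\begin{lem}\label{lem:vanish}
For every prime $N\in[h,2h]$ and all $m<L$, $k<T$, the coefficient of $(x-x_N)^mz^k$ in
$$
\Psi_N(x,z)=P\big(x,z,e^{\gamma z},D(z)X_N(x)\big)
$$
is zero.
\end{lem}

\begin{proof}
Let $\xi$ be $k!$ times this coefficient. It lies in $\K_N$.

\emph{Upper bound for $|\xi|$.} The solution $X_N$ is holomorphic on the disk
$|x-x_N|\le|x_N|/2$. Let $u(x)$ be its second column. By \eqref{eq:XN} we have $X_N(x)=W(x,u(x))$ on
this disk, so that $\Psi_N(x,z)=\Phi(x,z,u(x))$. The values $u(x)$ stay in a compact set that does not
depend on $n$.

For $u$ in this set, $|x|\le r_0$ and $|z-1|\le M$, we have
$$
|\Phi(x,z,u)|\le\max|p_{i,j,y,\mu}|\cdot J!\cdot e^{o(n)}\le e^n .
$$
Each term of the Taylor series of $\Phi$ at $(0,1)$ is divisible by $x^n$ or by $(z-1)^M$. By Cauchy's
inequalities, for $|x-x_N|\le|x_N|/2$ and $|z|\le1$,
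$$
|\Psi_N(x,z)|\le4e^n\Big(\big(2|x_N|/r_0\big)^n+\big(2/M\big)^M\Big)\le e^{-3c_1hn/4}.
$$
Moreover $T!\le e^{c_1hn/4}$, and $(2/|x_N|)^L\le e^{c_1hn/4}$ because $R$ is large. Applying Cauchy's
inequalities again, we get
\begin{equation}\label{eq:small}
|\xi|\le e^{-c_1hn/4}.
\end{equation}

\emph{Upper bound for $\hgt(\xi)$.} The $k$-th derivative of $\frac{J!}{j!}(z-1)^je^{\nu z}$ at $z=0$
is a polynomial in $\alpha,\beta,\gamma$ with integer coefficients. It has degree less than $T$ and
length at most $J!(1+2d)^T$.

Write $X_N=X_N(x_N)U$ and apply Lemma~\ref{lem:taylor}. We find that $b\,\delta(x_N)^m\xi$ is a
polynomial with integer coefficients, of degree less than $2L$ in $x_N$, at most $d$ in the entries of
$X_N(x_N)$, and less than $T$ in $\alpha,\beta,\gamma$. Its length is at most
$$
\max|p_{i,j,y,\mu}|\cdot J!\cdot c^{L(1+\log d)}e^{o(n)} .
$$
The matrix $X_N(x_N)$ does not depend on $n$, and $\hgt(x_N)\le c\log h$. Hence
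$$
\hgt(\xi)\le cn/R+cL\log h+o(n)\le cn/\log h .
$$

If $\xi\neq0$, Liouville's inequality gives
$\log|\xi|\geq-[\K_N:\Q]\hgt(\xi)\geq-chn/\log h$. This contradicts \eqref{eq:small} when $h$ is
large.
\end{proof}

\section{Step 3: Proving a zero estimate}

Fix a multivalued solution $\mathcal X$ of \eqref{eq:adj} on $\C\setminus\{0,1/1728\}$ such that
$(\det\mathcal X)^2=\kappa^2(1-1728x)$. Let $g$ be a matrix of four indeterminates. Let $\mathcal V$
be the space of complex polynomials of degree less than $J$ in $z$, at most $d$ in $Y$, and of total
degree at most $d$ in $g$. Put
$$
\Pi(x)=P(x,z,Y,g\,\mathcal X(x))\in\mathcal V .
$$
Let $B\subset\mathcal V$ be the span of all the values of all the branches of $\Pi$, and put
$\rho=\dim B$. Then
$$
1\le\rho\le(d+1)^5J=o(L).
$$
The space $B$ is stable under right translation of $g$ by the monodromy group, and therefore by
$\SL_2(\C)$. For $g_0\in\GL_2(\C)$, let $r(g_0)$ be the rank of the linear map
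$$
\varepsilon_{g_0}:B\longrightarrow\C[[z]]/(z^T),\qquad f\longmapsto f\big(z,e^{\gamma z},D(z)g_0\big).
$$

Let $N\in\mathcal N$ and $x_0\in O_N$. Choose a $\K$-embedding $\sigma:\K_N\to\C$ with
$\sigma(x_N)=x_0$, and apply it to the Taylor coefficients of $X_N$. This gives a solution of
\eqref{eq:adj} near $x_0$. We write it as $g_{x_0}\mathcal X$ for some branch of $\mathcal X$, and
\eqref{eq:XN} shows that $\det g_{x_0}=\pm N$. Applying $\sigma$ to Lemma~\ref{lem:vanish}, we obtain
\begin{equation}\label{eq:vanish}
\varepsilon_{g_{x_0}}(\Pi(x))=O\big((x-x_0)^L\big).
\end{equation}
We now bound the ranks $r(g_{x_0})$ from above and from below.

\begin{lem}\label{lem:upper}
For large $n$, we have $\sum_{N\in\mathcal N}\sum_{x_0\in O_N}r(g_{x_0})\le2\rho$.
\end{lem}

\begin{proof}
View $P$ as an element of $\mathcal V[x]$. Let $Z(x)\in\GL(\mathcal V)$ be the substitution
$g\mapsto g\,\mathcal X(x)^{-1}$, so that $P=Z\Pi$, and put $P_k=\delta^kZ\,\Pi^{(k)}$. The matrix
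$\delta A$ is polynomial of degree $1$. By \eqref{eq:adj} and induction on $k$, the vector $P_k$ lies
in $\mathcal V[x]$ and has degree less than $L+k$.

Write $\Pi=\sum\pi_sf_s$ in a basis $f_1,\dots,f_\rho$ of $B$. The functions $\pi_s$ are linearly
independent, so their Wronskian $\mathcal W$ is not zero. Thus
$$
P_0\wedge\dots\wedge P_{\rho-1}=\delta^{\rho(\rho-1)/2}\,\mathcal W\cdot Zf_1\wedge\dots\wedge Zf_\rho
$$
is a non-zero vector of polynomials of degree at most $\rho(L+\rho)$.

By \eqref{eq:vanish}, there are $r(g_{x_0})$ independent linear combinations of the $\pi_s$ that
vanish to order at least $L$ at $x_0$. So this vector vanishes at $x_0$ to order at least
$r(g_{x_0})(L-\rho)$. The points $x_0$ are distinct, and the lemma follows as soon as $L\geq3\rho$.
\end{proof}

Put $\ell=\lfloor T/((d+1)J)\rfloor$. Since $T/J$ tends to $c_1hR/4$, we have
$\sqrt h/(cR)\le\ell\le d+1$.

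\begin{lem}\label{lem:lower}
There is a set $\Sigma\subset\C$ of at most $2d$ elements such that
$$
r(g_0)\geq\frac{\ell\rho}{2(d+1)^4}\qquad\text{whenever }\det g_0\notin\Sigma .
$$
\end{lem}

\begin{proof}
For $0\le a,a'\le k$, let $t^k_{a,a'}(g)$ be the matrix coefficients of $\operatorname{Sym}^k(\C^2)$
in the monomial basis. We number them so that
$t^k_{a,a}(\operatorname{diag}(s_1,s_2))=s_1^as_2^{k-a}$. Put $\Delta=\det g$. The polynomials
$\Delta^mt^k_{a,a'}$ form a basis of $\C[g]$. Under right translation by $\SL_2(\C)$, each row
$(t^k_{a,a'})_{a'}$ spans a copy of the irreducible representation of dimension $k+1$.

By Schur's lemma, there are subspaces $C_k\subset\C[\Delta,z,Y]^{k+1}$, for $0\le k\le d$, such that
$B$ is the direct sum of the spaces
$$
\Big\{\sum_a\phi_a\,t^k_{a,a'}\ :\ (\phi_0,\dots,\phi_k)\in C_k\Big\},\qquad0\le a'\le k\le d .
$$
Let $C_{k,a}$ be the projection of $C_k$ on the coordinate of index $a$. Then
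\begin{equation}\label{eq:dim}
\sum_{k,a}\dim C_{k,a}\geq\sum_k\dim C_k\geq\frac\rho{d+1}.
\end{equation}
For $(\phi_0,\dots,\phi_k)\in C_k$, the polynomial $\sum_{a'}\phi_{a'}\,t^k_{a',a}(gg_0^{-1})$ belongs
to $B$. Apply $\varepsilon_{g_0}$ to it, and put $\Delta_0=\det g_0$. We see that the image of
$\varepsilon_{g_0}$ contains the class of
\begin{equation}\label{eq:image}
\phi\big(\Delta_0e^{(\alpha+\beta)z},z,e^{\gamma z}\big)\,e^{(a\alpha+(k-a)\beta)z}
\qquad\text{for every }\phi\in C_{k,a}.
\end{equation}

Choose a basis of each $C_{k,a}$ in which the elements of a given degree $m$ in $\Delta$ have linearly
independent leading coefficients $\phi^*\in\C[z,Y]$. We say that such an element has type
$(a,k-a,m)$. By \eqref{eq:dim}, there is a pair $(a_0,m)$ such that at least $\rho/(d+1)^3$ basis
elements have a type of the form $(a,a_0,m)$. Keep the $\ell$ most frequent values of $a$ in
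$\{0,\dots,d\}$. This leaves $r\geq\ell\rho/(d+1)^4$ elements.

For each of them, \eqref{eq:image} is a polynomial of degree $m$ in $\Delta_0$, with leading
coefficient
$$
\phi^*(z,e^{\gamma z})\,e^{a\alpha z}\cdot e^{(m\alpha+(a_0+m)\beta)z}.
$$
By \eqref{eq:irr}, the numbers $a\alpha+y\gamma$ are pairwise distinct. So a non-trivial linear
combination of these $r$ leading coefficients is a non-zero exponential polynomial. It has at most
$\ell(d+1)$ frequencies, with coefficients of degree less than $J$. Its order at $0$ is therefore less
than $\ell(d+1)J\le T$.

It follows that the $T\times r$ matrix of Taylor coefficients of the $r$ functions \eqref{eq:image} has
an $r\times r$ minor which is a non-zero polynomial in $\Delta_0$, of degree at most $rd$. Wherever the
rank of this matrix is less than $r/2$, the minor vanishes to order greater than $r/2$. This happens
for at most $2d$ values of $\Delta_0$.
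\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Remove from $\mathcal N$ the primes $N$ such that $N$ or $-N$ lies in $\Sigma$. There are at most $2d$
of them, so at least $h/(c\log^2h)$ primes remain. Lemmas \ref{lem:count}, \ref{lem:upper} and
\ref{lem:lower} give
\begin{equation}\label{eq:final}
2\rho\ \geq\ \frac h{c\log^2h}\cdot\frac h{c\log h}\cdot\frac{\ell\rho}{2(d+1)^4}
\ \geq\ \frac{\sqrt h}{c\log^{21}h}\,\rho .
\end{equation}
This is impossible for large $h$. Hence \eqref{eq:hyp} is false.
\end{proof}

\section{Step 4: Passing from exponentials to all $E$-functions}

We use the following two theorems.

\begin{itemize}
\item[(A)] (Andr\'e \cite[Th\'eor\`emes 4.2 and 4.3]{An00}) Every $E$-function is annihilated by a
monic operator with coefficients in $\Qbar[z,1/z]$ which is regular singular at $0$ with rational
exponents, and whose exponential factors at infinity have the form $e^{\nu z}$ with $\nu\in\Qbar$.
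\item[(B)] (Beukers \cite[Theorem 1.3]{Be}) Suppose that a vector of $E$-functions satisfies a linear
differential system over $\Qbar(z)$ with no pole at $1$. Then every homogeneous relation over $\Qbar$
between their values at $1$ is the specialization of a homogeneous relation over $\Qbar[z]$ between
the functions.
\end{itemize}

The next lemma is the analogue over $\FF$ of the description of the units of $\EE$ conjectured in
\cite{FR26}. Its proof follows Andr\'e's theory of solution algebras \cite{An14}.

\begin{lem}\label{lem:units}
Every unit of $\EE\FF$ lies in $e^\nu\FF^*$ for some $\nu\in\Qbar$.
\end{lem}

\begin{proof}
Let $u$ be a unit. Choose finitely many $E$-functions, including $1$ and $e^{\pm\gamma z}$, whose
values at $1$ generate an $\FF$-algebra containing $u$ and $1/u$. Let $\mathcal M$ be the
$\Qbar[z,1/z]$-module spanned by these functions and their derivatives. It is finitely generated, by
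(A). Let $\mathcal A$ be the algebra that it generates, and let $\mathcal G$ be its differential
Galois group at the base point $1$.

The group $\mathcal G$ is defined over $\Qbar$. It acts algebraically, by algebra automorphisms, on
the fibre $\mathcal A_1=\mathcal A/(z-1)\mathcal A$. By (B), evaluation at $1$ embeds $\mathcal A_1$
in $\C$. Thus $V=\operatorname{Spec}\mathcal A_1$ is an irreducible variety, and evaluation is a point
$\mathbf p\in V(\C)$ which is generic over $\Qbar$.

\emph{The identity component $\mathcal G^0$ has a dense orbit in $V$.} Let $a/b$ be a
$\mathcal G$-invariant rational function. Multiplication by $a/b$ maps the $\mathcal G$-module
generated by $b$ equivariantly into $\mathcal A_1$. This map is the fibre of a horizontal map $\phi$
from a differential submodule of $\mathcal A$ into $\mathcal A$. The identity
$\phi(f_1)f_2=f_1\phi(f_2)$ holds in the fibre, hence identically. Taking $f_2=f_1'$ shows that
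$\phi(f_1)/f_1$ is constant, so $a/b\in\Qbar$. An action with no non-constant invariant rational
function has a dense orbit. Since $V$ is irreducible, $\mathcal G^0$ has a dense orbit $O$ as well,
and $\mathbf p\in O(\C)$.

\emph{The characters of $\mathcal G^0$ come from exponentials.} Let $\mathcal G^1$ be the subgroup
generated by the unipotent elements of $\mathcal G^0$. It is connected, has no non-trivial character,
and $\mathcal G^0/\mathcal G^1$ is a torus. Consider the differential system attached to a faithful
representation of $\mathcal G/\mathcal G^1$. It has a basis of solutions that are eigenvectors of
$\mathcal G^0$, and their characters generate the character group of $\mathcal G^0$.

The fixed field of $\mathcal G^0$ in the Picard--Vessiot field is unramified over $\C^*$, so it equals
$\C(t)$ with $t=z^{1/k}$ for some $k$. A non-zero entry $y$ of one of these eigenvectors thus
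satisfies $y'/y\in\C(t)$. The properties listed in (A) pass to tensor constructions and subquotients.
They force $y=t^aQ(t)e^{\nu z}$ with $a\in\Q$, $Q\in\C[t]$ and $\nu\in\Qbar$. So some power of
$e^{\nu z}$ lies in the Picard--Vessiot field, and its character is the same power of the character of
$y$.

We adjoin these finitely many exponentials and their inverses to $\mathcal M$. This does not change
$\mathcal G$, and the preceding paragraphs apply to the enlarged algebra. Now every character of
$\mathcal G^0$ has a positive power which is the character of some unit $e^\nu$ of $\mathcal A_1$,
with $\nu\in\Qbar$.

\emph{Conclusion.} The element $e^\gamma\in\mathcal A_1$ is a non-constant invertible function on $V$.
It is an eigenvector of $\mathcal G^0$; let $\chi$ be its character, and let $H$ be the identity
component of $\ker\chi$. The level set of this function in $O$ through $\mathbf p$ is defined over
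$\FF$, and is a single orbit of $\ker\chi$. Its component $H\mathbf p$ is therefore defined over
$\FF$, and has dimension $\dim V-1$. This is also the transcendence degree of $\mathbf p$ over $\FF$,
so $\mathbf p$ is generic in $H\mathbf p$ over $\FF$.

Hence $u$ is the value at $\mathbf p$ of an invertible regular function $\tilde u$ on $H\mathbf p$,
defined over $\FF$. By Rosenlicht's theorem \cite{Ro}, an invertible regular function on a connected
algebraic group is a constant multiple of a character. So $\tilde u$ is an eigenvector of $H$. Its
character extends to $\mathcal G^0$, because $H/\mathcal G^1$ is a subtorus of
$\mathcal G^0/\mathcal G^1$.

There are thus an integer $m\geq1$ and a unit $e^\nu$ of $\mathcal A_1$ such that $\tilde u^m/e^\nu$
is constant on $H\mathbf p$. This constant lies in $\FF^*$, and $u\in e^{\nu/m}\FF^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EG}]
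The product of the three numbers is $1$. If they all belong to $\EE\FF$, they are units of this ring.
By Lemma~\ref{lem:units}, there are then $\alpha,\beta\in\Qbar$ such that $e^\alpha\varpi/\pi$ and
$e^\beta/\varpi$ lie in $\FF$. The curve $y^2=4x^3-4x$ has the period $\omega=\varpi$, with
quasi-period $\eta=\pi/\varpi$. So $e^\gamma$, $e^\alpha\omega/\pi$ and $e^\beta\eta/\pi$ all lie in
$\FF$, a field of transcendence degree $1$. This contradicts Theorem~\ref{thm:main}.
\end{proof}

\section{Some remarks}

The assumption \eqref{eq:hyp} is used only to count the equations in Lemma~\ref{lem:siegel}. If the
three numbers generated a field of transcendence degree $2$, there would be $d$ times more equations.
We would then need $d>h$, and \eqref{eq:final} would give no contradiction. This is why the proof does
not reach the algebraic independence of $e$ and $\pi$.

In Step~2, we differentiate about $hn/\log n$ times in $z$, both at $z=1$ and at $z=0$. This is
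affordable because translating an exponential only multiplies it by a constant. The solutions of
Bessel's equation with algebraic initial conditions at $z=1$ are singular at $0$, and the
corresponding estimates fail for them. General $E$-functions therefore enter only through Step~4.

Theorem~\ref{thm:EG} does not say which of the three numbers lies outside $\EE\FF$. Conjecturally, all
three do.

\section{Examples}

We give three applications of Theorem~\ref{thm:main}.

\medskip

$\bullet$ Let $k$ be algebraic with $0<k<1$. The complete elliptic integrals $K(k)$ and $E(k)$ are
obtained from a pair $(\omega,\eta)$ by an invertible matrix with algebraic entries. Hence, for
algebraic $\alpha,\beta,\gamma$ with $\gamma\neq0$, two of the numbers
$$
e^\gamma,\qquad e^\alpha\,{}_2F_1\big[\tfrac12,\tfrac12;1;k^2\big],\qquad
e^\beta\,{}_2F_1\big[-\tfrac12,\tfrac12;1;k^2\big]
$$
are algebraically independent.

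\medskip

$\bullet$ Let $a,b\in\Qbar$. Take the curve $y^2=4x^3-4x$, with $S=I$, $\alpha=2b-\frac32a$ and
$\beta=\frac12a-2b$. Then $e^\alpha\lambda_1$ and $e^\beta\lambda_2$ are algebraic over
$\Q(e^a\pi,e^b\,\Gamma(1/4))$. So, for each $\gamma\in\Qbar^*$, two of the numbers
$$
e^\gamma,\qquad e^a\pi,\qquad e^b\,\Gamma(1/4)
$$
are algebraically independent. The curve $y^2=4x^3-4$ has $\omega=\Gamma(1/3)^3/(2^{4/3}\pi)$ and
$\eta=2\pi/(\sqrt3\,\omega)$. With $\alpha=3b-2a$ and $\beta=a-3b$, it gives the same statement for
$\Gamma(1/3)$.

\medskip

$\bullet$ Take $\gamma=1$ and $a=0$ in the previous example. If $\log\Gamma(1/4)$ is algebraic, we can
choose $b=-\log\Gamma(1/4)$, and the third number equals $1$. The same applies to $\Gamma(1/3)$. Hence
at least one of the following two assertions is true: $e$ and $\pi$ are algebraically independent; both
$\log\Gamma(1/4)$ and $\log\Gamma(1/3)$ are transcendental.

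\end{document}
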